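\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem*{thm*}{Theorem}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\M}{\mathcal M}
\newcommand{\E}{\mathcal E}
\newcommand{\A}{\mathcal A}
\newcommand{\G}{\mathcal G}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}

\begin{document}
\title{Gluing Embedded Minimal Surfaces of Arbitrarily Fast Area Growth%
\thanks{Mathematics Subject Classification 2020: Primary 53A10; Secondary 53C42, 35J93.}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct connected, properly embedded minimal surfaces in $\R^3$ whose area grows faster than any prescribed function. They are obtained from infinitely many planes by replacing each line of intersection with a Scherk tower. The main step is to fit a tower to two slightly curved sheets, under a smallness condition which does not depend on the number of its handles.
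\end{abstract}

\tableofcontents

\section{Introduction}

By the monotonicity formula, the area of a proper minimal surface in $\R^3$ grows at least quadratically. In the classical embedded examples it never grows faster than cubically. The growth is quadratic for the catenoid and for Scherk's singly periodic surfaces, and cubic for the helicoid and for the triply periodic surfaces. Meeks and Rosenberg \cite{MR} proved the cubic bound for every connected, properly embedded minimal surface of bounded curvature. With no assumption on curvature, Collin, Kusner, Meeks and Rosenberg \cite{CKMR} proved that the middle ends of a properly embedded minimal surface have quadratic area growth.

This leaves the question whether the cubic bound, or any bound at all, holds for every connected, properly embedded minimal surface. Both connectedness and embeddedness are needed to make it a real question. A family of parallel planes can have arbitrarily fast growth. So can a properly immersed surface, since it can be made to pass through each point of a discrete set as often as one likes \cite{AC}. To our knowledge, no connected embedded example with more than cubic growth has been available.

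The closest earlier constructions replace the intersection curves of minimal surfaces by Scherk's singly periodic surfaces, or \emph{towers}. Traizet \cite{T1} did this for finitely many planes parallel to a line, and Kapouleas \cite{K1} for coaxial catenoids and planes. In those works a large symmetry group keeps the number of independent handles bounded. Kapouleas has also outlined a construction without symmetry \cite{K2}. By another method, Traizet \cite{T2} obtained a properly embedded minimal surface of unbounded curvature.

Here we treat infinitely many planes, which may be packed as densely as we wish. The handles then have to shrink as the planes crowd together. The first towers produce a small but fixed ripple in the sheets, and later towers must follow this ripple although their handles are incomparably smaller than it is. We therefore need a gluing result which is uniform in the number $m$ of handles per period.

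The construction runs as follows. The equation for a displacement $\xi$ of a tower with unit normal $\nu$ has the form
$$L(\xi\cdot\nu)+\nu\cdot\dv Q(d\xi)=g,$$
where $L$ is the Jacobi operator and $Q$ is at least quadratic. Only $d\xi$ needs to be small, so a handle may move by many times its own size. We invert $L$ one Floquet--Bloch frequency at a time, using the Gauss map as Montiel and Ros do \cite{MoR}. The inverse is uniformly bounded, except for an obstruction $\lambda$ which corresponds to sliding the handles along the tower. The restoring force for this motion is only of order $1/m$. We show by a flux computation that the full nonlinear obstruction is also of order $1/m$, even for complex displacements. Cauchy's estimates then allow us to solve $\lambda=0$ on a ball independent of $m$. Finally, each tower acts on its two sheets as a tiny source term, and one application of the Schauder--Tychonoff theorem makes all these sources consistent.

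The outcome is the following theorem, whose proof ends in section \ref{sec:all}. We write $B_R$ for the ball of radius $R$ about the origin.

\begin{thm*}
For every increasing function $F:[0,\infty)\to[0,\infty)$ there is a connected, properly embedded, singly periodic minimal surface $\Sigma\subset\R^3$ such that
$$\operatorname{Area}(\Sigma\cap B_R)\ge F(R)\qquad\text{for all }R\ge4.$$
\end{thm*}

Taking products with $\R^{n-3}$ gives connected, properly embedded minimal hypersurfaces of arbitrarily fast volume growth in $\R^n$ for every $n\ge3$.

\section{Rudiments}

The coordinates of $\R^3$ are $(x,y,z)$, and $e_y$ is the unit vector of the $y$-axis. On a plane $P$ parallel to $e_y$ we fix a unit tangent $e\perp e_y$, a unit normal $n$, and Euclidean coordinates $(r,y)$ with $\partial_r=e$. Functions on $P$ are always even and $2\pi$-periodic in $y$. The normal graph of $u$ has mean curvature
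$$\M u=\dv\bigl(\nabla u/\sqrt{1+|\nabla u|^2}\bigr).$$
The \emph{moments} of $u$ are the pair $\mu(u)=\bigl(\frac1{2\pi}\iint\varphi_b(r)u\,dr\,dy\bigr)_{b=0,1}$. Here $\varphi_0,\varphi_1\in C^\infty_c(1,2)$ are fixed so that $\mu(A+Br)=(A,B)$. We also put
$$\|f\|_*=\sum_{l\in\Z}\|f\|_{C^{3,1/2}(\{l\le r\le l+2\})}.$$

\begin{lemma}\label{graphs}
There are constants $\delta_*>0$ and $C$ with the following properties.
\begin{enumerate}
\item Two weak solutions of $\M u=f$ on $P$ with $|\nabla u|\le\delta_*$ and equal moments coincide.
\item If $\|f\|_*+|\mu|\le\delta_*/C$, there is a solution $w=w[f,\mu]$ with moments $\mu$ and
$$\sup|w(0,\cdot)|+\|\nabla w\|_{C^{4,1/2}}\le C(\|f\|_*+|\mu|).$$
It is Lipschitz in $(f,\mu)$ for these norms.
\item If $f=0$ for $r\le0$ and $\|e^rf\|_{C^1}\le\delta_*/C$, there is a solution $u=u[f]$ with
$$\sup|\nabla u|+\sup_{r\ge0}|u|\le C\|e^rf\|_{C^1}.$$
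It is Lipschitz in $f$ for these norms.
\end{enumerate}
\end{lemma}

\begin{proof}
The equation is $\Delta u=\dv T+f$, where $T=T(\nabla u)$ vanishes to third order. First regard $T$ as given. The $y$-average $\bar u$ satisfies $\bar u'=\bar T_r+\int\bar f+\mathrm{const}$, and the moments fix the two constants of integration. The remainder $u-\bar u$ is given by a Green's function which decays like $e^{-|r|}$. Hence
$$\|\nabla u\|\le C(\|T\|+\|f\|_*+|\mu|),$$
both in the uniformly local $L^2$ norm and in $C^{4,1/2}$. The first version, applied to a difference of solutions, gives 1. The second gives 2 by the contraction principle. For 3, fix the constants by requiring that $\bar u\to0$ as $r\to+\infty$, and apply the contraction principle to $\nabla u$ in $\min(1,e^{-r/2})\,C^{0,1/2}$.
\end{proof}

Next let $P_1,P_2$ be planes through the $y$-axis, with frames $(e_i,n_i)$, meeting at an angle $\theta\in[\theta_0,\pi/2]$. In the rest of this section, and in sections \ref{sec:short}--\ref{sec:two}, constants depend only on $\theta_0>0$. Let $\iota:S\to\R^3$ be the Scherk tower of period $2\pi$ associated with these planes. It depends smoothly on $\theta$ and has the following classical properties; see \cite{Ka,K1}.

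\begin{itemize}
\item $S$ is a connected, properly embedded minimal surface. It is invariant under the translation $\tau:y\mapsto y+2\pi$, under $y\mapsto-y$, and under the reflections in the two planes bisecting $P_1$ and $P_2$.
\item The Gauss map $\nu$ identifies $S/\tau$ conformally with $S^2\setminus\{\pm n_1,\pm n_2\}$, and commutes with the three reflections.
\item $S$ consists of a connected \emph{core}, compact modulo $\tau$, and four \emph{wings}, one for each $e\in\{\pm e_1,\pm e_2\}$. A wing has conformal coordinates $(s,y)$, $s\ge0$, in which
$$\iota=\mathrm{const}+se+ye_y+O(e^{-s}),\qquad \nu=\nu_\infty+O(e^{-s}),$$
with all derivatives. We put $s=0$ on the core.
\end{itemize}
It follows that intrinsic distances in $S$ are at most $C$ times Euclidean distances.

Let $L=\Delta+|d\nu|^2$ be the Jacobi operator. On a wing, $L=\omega^{-1}(\partial_s^2+\partial_y^2+q)$ with $\omega=1+O(e^{-s})$ and $q=O(e^{-2s})$. The Gauss map turns $LU=0$ into $(\Delta_{S^2}+2)U=0$. So the bounded $\tau$-periodic Jacobi fields are the functions $a\cdot\nu$ with $a$ constant. Among them, $\nu_y=O(e^{-s})$. Since $y$ is harmonic on $S$,
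\begin{equation}\label{conj}
L(e^{i\alpha y}\phi)=e^{i\alpha y}\bigl(L\phi+2i\alpha\nabla y\cdot\nabla\phi-\alpha^2|\nabla y|^2\phi\bigr).
\end{equation}
Dot products are complex bilinear, and integrals are over $S/\tau$ unless stated otherwise.

Put $\kappa=x\nu_x+z\nu_z$. This function is periodic, and equals $\mathrm{const}+O((1+s)e^{-s})$ on each wing. Dilation gives the Jacobi field $\iota\cdot\nu=y\nu_y+\kappa$. From $\Delta|\iota|^2=4$ and the symmetry of $d\nu$ we also get $L\bigl(y\,\iota\cdot\nu-\frac12|\iota|^2\nu_y\bigr)=-2\nu_y$. When expanded, these two facts read
\begin{equation}\label{kappa}
L\kappa=-2\nabla y\cdot\nabla\nu_y,\qquad
|\nabla y|^2\nu_y+2\nabla y\cdot\nabla\kappa=-2\nu_y+\tfrac12L\bigl((x^2+z^2)\nu_y\bigr).
\end{equation}
By Green's formula, therefore,
\begin{equation}\label{int}
\int(a\cdot\nu)\,\nabla y\cdot\nabla\nu_y=0,\qquad
\int\nu_y\bigl(|\nabla y|^2\nu_y+2\nabla y\cdot\nabla\kappa\bigr)=-2\int\nu_y^2.
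\end{equation}

For $|\alpha|\le\frac12$, an \emph{$\alpha$-wave} is a complex function or tensor $v$ on $S$ with $\tau^*v=e^{2\pi i\alpha}v$. A \emph{window} is one of the following subsets of $S/\tau$: the set $\{s\le1\}$, or an annulus $\{l\le s\le l+1\}$, $l=1,2,\dots$, of a wing. Let $[v]_j$ be the supremum of the $H^j$ norms of $v$ over all windows. We say that $v=O(h(s))$ in $H^j$ if this bound holds window by window. Put
$$\tn v=[\nabla v]_2+\|v\|_{L^2(\{s\le1\})},$$
so that $|v|\le C(1+s)\tn v$. For $\alpha\ne0$, right-hand sides are measured by
$$\|\Phi\|_\alpha=\inf\bigl\{[T]_2+[e^{s/2}h]_1+|\alpha|^{-1}[g]_1\ :\ \Phi=\dv T+h+g\bigr\},$$
where $T,h,g$ are $\alpha$-waves. For $\alpha=0$ we replace the last term by the sum of the $H^1$ norms of $g$ over all windows.

Finally, fix a cut-off $\chi\ge0$ on $S/\tau$ which is even in $y$, equals $1$ on the core, and is supported in $\{s<1\}$. Put $Z=\chi\nu_y$.

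\section{The Gluing Theorem}

\subsection{Arranging the Planes}\label{sec:planes}

Choose $0=h_1<h_2<\dots\to\infty$ so that each interval $[l,l+1)$, $l=0,1,\dots$, contains at least $F(l+5)$ terms, and so that $\Delta_j=h_{j+1}-h_j\le1$. Define slopes by
$$t_1=\frac{\Delta_1}{10},\qquad t_k=\frac{\Delta_k\,t_{k-1}}{10(h_k+1)}.$$
Let $P_j$ be the plane $z=h_j+t_jx$, with $r$ measured from the line $x=0$ and increasing with $x$. Any two of these planes meet, and they do so in the region $x\ge10$. For $k>j$ their angle is at least the angle $\theta_j$ between $P_j$ and $P_{j+1}$. Let $r_{jk}\ge10$ be the value of $r$ on $P_j$ along $P_j\cap P_k$.

We call the graph $G_j$ of a Lipschitz function $u_j$ on $P_j$ \emph{admissible} if $|\nabla u_j|\le t_j/100$ everywhere and $|u_j|\le t_j/100$ for $r\ge0$.

\begin{lemma}\label{apart}
Every family $(G_j)$ of admissible graphs is locally finite. There are numbers $d_{jk}=d_{kj}\in(0,\frac14)$, independent of the family, such that $G_j\cap G_k$ is at distance at least $20d_{jk}$ from every $G_l$ with $l\ne j,k$.
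\end{lemma}

\begin{proof}
Each $G_j$ is a graph of slope less than $1$ over the $(x,y)$-plane, and passes within distance $1$ of $(0,0,h_j)$. This gives local finiteness, uniformly in the family.

Let $j<k<l$. For $x\le1$ the vertical distance between $P_j$ and $P_k$ is at least $t_j(1+|x|)/2$, so $G_j$ and $G_k$ are disjoint there. For $x\ge1$ the vertical distance from $G_j$ to $P_j$ is at most $t_j/50$. So on $G_j\cap G_k$ we have $1\le x\le2(h_k+1)/t_{k-1}$, and hence $t_kx\le\Delta_k/5$. For such $x$, the plane $P_l$ lies at least $4\Delta_k/5\ge8t_k$ above $P_k$. Thus no three of the graphs have a common point. The admissible graphs over each plane form a compact set for locally uniform convergence, and the existence of $d_{jk}$ follows.
\end{proof}

Until section \ref{sec:all} we study a single crossing, and $P_1,P_2$ again denote any two planes through the $y$-axis with angle in $[\theta_0,\pi/2]$.

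\subsection{Right-Inverting $L$ on Short Waves}\label{sec:short}

\begin{prop}\label{short}
Let $0<|\alpha|\le\frac12$. For each $\alpha$-wave $\Phi$ with $[\Phi]_1<\infty$ there is a unique $\alpha$-wave $U$ with $[U]_3<\infty$ and $LU=\Phi$. If $|\alpha|\ge\alpha_0>0$, then $[U]_3\le C(\alpha_0)[\Phi]_1$.
\end{prop}

\begin{proof}
On $\alpha$-waves the flat Laplacian has a Green's function which decays like $e^{-|\alpha||s|}$. Hence $L$ is Fredholm, its index is zero by self-adjointness, and the elements of its kernel decay exponentially. Let $U$ be such an element. We regard it as a section of a flat line bundle on the punctured sphere, where it lies in the null space of the Hermitian form
$$I(U)=\int_{S^2}|\nabla U|^2-2|U|^2 .$$
We may assume that $U$ is even or odd under each of the two bisecting reflections.

Suppose $U$ is odd under one of them. Then $|U|$ vanishes on a great circle which contains no puncture. The first Dirichlet eigenvalue of a hemisphere is $2$, and $|\nabla|U||\le|\nabla U|$. So on each hemisphere $|U|$ is a multiple of the first eigenfunction. Since $|U|\to0$ at the punctures, $U=0$.

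Suppose $U$ is even under both. The bundle is trivial on each hemisphere $\{\pm\nu_y>0\}$. Let $\phi_\pm$ equal $\nu_y$ on that hemisphere and $0$ on the other. Then $I$ vanishes on the span of $U,\phi_+,\phi_-$. Now take a non-zero function on one hemisphere which is even under both reflections and has mean zero. Its Rayleigh quotient is at least $6$, because its even extension to $S^2$ involves only spherical harmonics of even, non-zero degree. Thus $I$ is positive definite on a subspace of codimension two of the doubly even sections, and $U$ must be a combination of $\phi_+$ and $\phi_-$. By unique continuation $U$ is a multiple of $\nu_y$ on all of $S$. Since $\alpha\ne0$, this forces $U=0$.

So $L$ is invertible. After conjugation by $e^{i\alpha y}$ it depends continuously on $(\alpha,\theta)$, and the uniform bound follows by compactness.
\end{proof}

\subsection{Right-Inverting $L$ on Long Waves}

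As $\alpha\to0$, solutions contain a large translation. Accordingly, we write
\begin{equation}\label{split}
U=\frac{e^{i\alpha y}}{i\alpha}\,a\cdot\nu+v,\qquad a\in\C^3,\qquad \int\chi\,e^{-i\alpha y}v\,\nu=0 .
\end{equation}
Every $\alpha$-wave with $\alpha\ne0$ has a unique such decomposition. On a wing, $v_0(s)$ denotes the coefficient of $e^{i\alpha y}$ in the Fourier series of $v$.

\begin{lemma}\label{wing}
If $\alpha\ne0$, $[U]_3<\infty$ and $LU=\Phi+\lambda e^{i\alpha y}Z$ with $\lambda\in\C$, then
\begin{gather}
\tn v\le C\bigl(\|\Phi\|_\alpha+|a|+|\lambda|+\|e^{-s/2}v\|_{H^1(S/\tau)}\bigr),\label{basic}\\
\bigl|v_0'+|\alpha|v_0-i\sgn(\alpha)\,a\cdot\nu_\infty\bigr|\le C\|\Phi\|_\alpha+Ce^{-s/2}\bigl(|a|+|\lambda|+\tn v\bigr).\label{slope}
\end{gather}
\end{lemma}

\begin{proof}
By (\ref{conj}),
\begin{equation}\label{Lv}
Lv=\Phi+e^{i\alpha y}\bigl(\lambda Z-2\nabla y\cdot\nabla(a\cdot\nu)-i\alpha|\nabla y|^2\,a\cdot\nu\bigr).
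\end{equation}
On a wing this becomes $(\partial_s^2+\partial_y^2)v=\Psi$, where
$$\Psi=\omega\Phi-i\alpha(a\cdot\nu_\infty)e^{i\alpha y}-qv+O\bigl(e^{-s}(|a|+|\lambda|)\bigr).$$
Since $v_0$ is bounded and $v_0''-\alpha^2v_0=\Psi_0$, we have
$$v_0'+|\alpha|v_0=-\int_s^\infty e^{-|\alpha|(t-s)}\Psi_0(t)\,dt=:Y(s).$$
The contribution of $\Phi$ to $Y$ is $O(\|\Phi\|_\alpha)$; for the term $\dv T$, integrate by parts. The second term of $\Psi$ contributes $i\sgn(\alpha)\,a\cdot\nu_\infty$. This proves (\ref{slope}), and shows that $\sup|Y|$ is bounded by the right side of (\ref{basic}). Integrating once more,
$$|\alpha v_0|+|v_0'|\le C\bigl(|v_0(0)|+\sup|Y|\bigr).$$
The other Fourier modes of $v$ have frequency at least $\frac12$ in absolute value. On their sum the Green's function decays like $e^{-|s|/2}$, so this sum is controlled by $[\Psi]_1$ and by $v$ near $s=0$. Interior elliptic estimates now give (\ref{basic}).
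\end{proof}

\begin{prop}\label{long}
There is $\alpha_0\in(0,\frac12)$ such that the following holds for $0<|\alpha|\le\alpha_0$.
\begin{enumerate}
\item For every $\alpha$-wave $\Phi$ with $\|\Phi\|_\alpha<\infty$ and every $p\in\C$, there is a unique pair $(U,\lambda)$ with $[U]_3<\infty$ and
$$LU=\Phi+\lambda e^{i\alpha y}Z,\qquad a_y=p.$$
It satisfies $|a|+\tn v+|\lambda|\le C(\|\Phi\|_\alpha+|p|)$.
\item If $\Phi=0$, then $\lambda=\sigma(\alpha)p$ with $|\sigma(\alpha)|\ge|\alpha|/C$.
\end{enumerate}
\end{prop}

\begin{proof}
Suppose the estimate in 1 fails. Then there is a sequence of solutions with $\alpha\to0$, $\|\Phi\|_\alpha+|p|\to0$ and $|a|+\tn v+|\lambda|=1$. Pass to a subsequence along which $\sgn\alpha$ is constant and $\theta,a,\lambda$ converge. We may also assume that $v$ converges in the weighted $H^1$ norm of (\ref{basic}). By (\ref{basic}) the limit $(a,v,\lambda)$ is non-zero. It has $a_y=0$, the function $v$ is periodic, and (\ref{Lv}) gives
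$$Lv=\lambda Z-2\nabla y\cdot\nabla(a\cdot\nu).$$
By (\ref{slope}), on each wing $v=\pm i(a\cdot\nu_\infty)s+\mathrm{const}$ up to exponentially decaying terms. The sign is the same on all wings.

Multiply the equation by $\nu_y$ and integrate. By (\ref{int}) and an integration by parts, $\lambda=0$. Next multiply by $\bar a\cdot\nu$ and integrate. The right side is odd in $y$, so it contributes nothing, while the left side gives $\pm2\pi i\sum_{\rm wings}|a\cdot\nu_\infty|^2$. Hence $a=0$. Now $v$ is a bounded periodic Jacobi field, and it vanishes by (\ref{split}). This contradiction proves the estimate, and with it uniqueness.

By proposition \ref{short} we may set $U=L^{-1}\Phi+\lambda L^{-1}(e^{i\alpha y}Z)$. Then $a_y=p$ is one linear equation for $\lambda$, so uniqueness implies existence.

For 2, let $(U,\lambda)$ be the solution with $\Phi=0$ and $p=1$. Put $U'=e^{i\alpha y}(\nu_y/(i\alpha)+\kappa)$. By (\ref{conj}) and (\ref{kappa}),
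$$LU'=e^{i\alpha y}\bigl(i\alpha(|\nabla y|^2\nu_y+2\nabla y\cdot\nabla\kappa)-\alpha^2|\nabla y|^2\kappa\bigr),$$
so $\|LU'\|_\alpha=O(\alpha)$. The vector attached to $U'$ by (\ref{split}) is $e_y+O(\alpha)$. By part 1, the decomposition $(a,v)$ of $U-U'$ therefore has $|a|+\tn v=O(\alpha)$. Using the first identity in (\ref{int}), we find
$$\int e^{-i\alpha y}\nu_y\,L(U-U')
=\int\Bigl(\frac{a\cdot\nu}{i\alpha}+e^{-i\alpha y}v\Bigr)\bigl(-2i\alpha\nabla y\cdot\nabla\nu_y-\alpha^2|\nabla y|^2\nu_y\bigr)=O(\alpha^2).$$
By the second identity, this says that
$$\lambda\int\chi\nu_y^2=-2i\alpha\int\nu_y^2+O(\alpha^2).$$
Decreasing $\alpha_0$ finishes the proof.
\end{proof}

It remains to treat $\alpha=0$. Let $m$ be a large odd integer. For a map $\xi:S/\tau^m\to\C^3$ define $M(\xi)\in\C^4$ by
$$M(\xi)_{i,b}=\frac1{2\pi m^3}\int_0^{2\pi m}\!\!\int_0^\infty\varphi_b(s/m)\;n_i\cdot\xi\;ds\,dy,\qquad i=1,2,\quad b=0,1,$$
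where we integrate over the wing in the direction $+e_i$. These are the linearized moments of two wings after scaling by $1/m$.

\begin{prop}\label{zero}
For $m$ large, to each even periodic $\Phi$ with $\|\Phi\|_0<\infty$ and each $c\in\C^4$ one can linearly assign a vector $a\perp e_y$ and an even periodic $v$ such that
$$Lv=\Phi,\qquad M(ma+v\nu)=c,\qquad |a|+\tn v\le C(\|\Phi\|_0+|c|).$$
Real data give real solutions.
\end{prop}

\begin{proof}
On each wing solve $(\partial_s^2+\partial_y^2)v=\omega\Phi$, integrating twice for the $y$-average and using the Green's function for the rest. After cutting off near the core we have $\tn v\le C\|\Phi\|_0$, and the remaining error is $O(e^{-s}\|\Phi\|_0)$ in $H^1$.

By the Fredholm alternative on $S^2$, such an error is $L$ of a bounded function if it is orthogonal to the components of $\nu$. Orthogonality to $\nu_y$ holds by parity. If $\zeta$ is a cut-off equal to $1$ far out on one wing, then $\int\nu\,L(\zeta s)=2\pi\nu_\infty$. So we meet the other two conditions by adding multiples of $\zeta s$ on the wings $-e_1$ and $-e_2$. This solves $Lv=\Phi$ with the required bound.

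The same argument gives even Jacobi fields $J_1,J_2$ with $\tn{J_j}\le C$ and $J_j=\delta_{ij}s+O(1)$ on the wing $+e_i$. Now
$$M(ma)_{i,b}=(n_i\cdot a)\,\delta_{b0},\qquad M(J_j\nu)_{i,b}=\pm\delta_{ij}\delta_{b1}+O(1/m),\qquad |M(v\nu)|\le C\tn v.$$
We obtain the prescribed value $c$ by choosing $a$ and adding a combination of $J_1,J_2$.
\end{proof}

\subsection{Removing the Obstruction}

A tensor $T$ on $S/\tau^m$ is uniquely a sum $\sum_{|k|<m/2}T_k$ of $(k/m)$-waves. With $\langle k\rangle=1+|k|$, define
$$\|T\|_\A^2=\sum_k\langle k\rangle^2[T_k]_2^2,\qquad
\|g\|_\G^2=\sum_k\Bigl(m\sum_{l\ge0}\ \sup_{W\subset\{lm\le s\le(l+1)m\}}\|g_k\|_{H^1(W)}\Bigr)^2,$$
where $W$ runs over windows. We have $\sum_k[T_k]_2\le C\|T\|_\A$, and reduction modulo $m$ does not increase $\langle k\rangle$. Since multiplication by $H^2$ functions preserves $H^2$ and $H^1$, Young's inequality gives
\begin{equation}\label{alg}
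\|TT'\|_\A\le C\|T\|_\A\|T'\|_\A,\qquad\|Tg\|_\G\le C\|T\|_\A\|g\|_\G .
\end{equation}
Here and below, \emph{no constant depends on $m$}.

A \emph{slow function} is a sum $p(y)=\sum_{0<|k|\le\alpha_0m}p_ke^{iky/m}$, and we put $|p|_j^2=\sum\langle k\rangle^{2j}|p_k|^2$. A \emph{displacement} is a pair $(\gamma,v)$, written $\xi=\gamma(y)+v\nu$, where $v$ is a function on $S/\tau^m$ and
$$\gamma(y)=ma_0+\sum_{0<|k|\le\alpha_0m}\frac{m}{ik}\,a_ke^{iky/m},\qquad a_k\in\C^3.$$
We require $v,\gamma_x,\gamma_z$ to be even in $y$ and $\gamma_y$ to be odd. The norm is given by
$$\|\xi\|^2=\sum_k\langle k\rangle^2\bigl(|a_k|^2+\tn{v_k}^2\bigr).$$
Since $d\nu$ decays exponentially, $\|d\xi\|_\A\le C\|\xi\|$. On the other hand, $\gamma$ may be as large as $m\|\xi\|$.

For $X=\iota+\xi$, let $H=dX\cdot dX$ be the induced metric, regarded as an endomorphism of $TS$. Put
$$\Pi(dX)=\sqrt{\det H}\;H^{-1}dX,\qquad\E(X)=\dv\Pi(dX).$$
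For real $X$, $\E(X)$ is the mean curvature vector times the area density. Thus
\begin{equation}\label{normal}
\E(X)\cdot dX=0.
\end{equation}
By analytic continuation, this identity also holds for complex $\xi$ with $d\xi$ small. Expanding in $\xi$,
$$\nu\cdot\E(X)=L(\xi\cdot\nu)+\nu\cdot\dv Q(d\xi).$$
By (\ref{alg}), $Q$ is a bounded holomorphic map from a fixed ball of $\A$ into $\A$. It vanishes to second order at $0$.

Let $g$ be even, let $p$ be an even slow function, and let $c\in\C^4$. We seek a displacement $\xi$ and an odd slow function $\lambda$ with
\begin{equation}\label{ext}
\nu\cdot\E(\iota+\xi)=g+\lambda(y)Z,\qquad\gamma_y'=p,\qquad M(\xi)=c.
\end{equation}
Consider first the linear equation $L(\xi\cdot\nu)=\Phi+\lambda Z$, with $\Phi=\nu\cdot\dv T+g$ even. Since $\nu\cdot\dv T=\dv(\nu\cdot T)-T\cdot d\nu$, we have
$$\Bigl(\sum_k\langle k\rangle^2\|\Phi_k\|_{k/m}^2\Bigr)^{1/2}\le C(\|T\|_\A+\|g\|_\G).$$
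Apply proposition \ref{short} for $|k|>\alpha_0m$, proposition \ref{long} for $0<|k|\le\alpha_0m$, and proposition \ref{zero} for $k=0$. Only $k=0$ contributes to $M$. By uniqueness in the first two propositions, the resulting solution operator respects parity and complex conjugation.

The contraction principle now solves (\ref{ext}) for $(p,g,c)$ in a complex ball of fixed radius. The solution is holomorphic in the data, is real for real data, and satisfies
$$\|\xi\|+|\lambda|_1\le C(|p|_1+\|g\|_\G+|c|).$$
In a weaker norm the obstruction is much smaller than this bound suggests.

\begin{lemma}\label{key}
There are $\delta>0$ and $C$ such that every complex solution of (\ref{ext}) with $\|\xi\|+|\lambda|_1+\|g\|_\G\le\delta$ satisfies $|\lambda|_0\le C/m$.
\end{lemma}

\begin{proof}
Put $D=\tau^*-1$. For $j\in\Z/m$ let $I_j=\{|y-2\pi j|\le2\pi\}$. For a window $W$, let $W_j$ be the part of its preimage in $S$ which lies over $I_j$, and let $s(W)$ be the least value of $s$ on $W$. Define
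$$\epsilon_j^2=\int_{I_j}\bigl(|\gamma''|^2+|\gamma'''|^2+|\lambda'|^2\bigr)dy
+\sum_We^{-s(W)/5}\bigl(\|Dv\|^2_{H^3(W_j)}+\|g\|^2_{H^1(W_j)}\bigr).$$
The operator $D$ multiplies a $(k/m)$-wave by $O(k/m)$. So Parseval's identity on $\Z/m$ gives
$$\frac1m\sum_j\epsilon_j^2\le\frac C{m^2},\qquad\frac1m\sum_j|\lambda(2\pi j)|^2=|\lambda|_0^2 .$$
It is therefore enough to prove that $|\lambda(2\pi j)|\le C\epsilon_j$. Parity will not be used, so we take $j=0$. Since $\lambda$ is bounded, it suffices to prove $|\lambda(0)|\le C\epsilon$ whenever $\epsilon_0<\epsilon<\delta^2$. Put $\ell=\log(1/\epsilon)$.

\emph{Step 1: making the solution periodic.} Take $\psi\in C_c^\infty(-2\pi,2\pi)$ whose translates by $2\pi\Z$ sum to $1$. Put
$$\tilde v=\sum_{l\in\Z}(\tau^l)^*\bigl(\psi(y)v\bigr),\qquad
\tilde X=\iota+\gamma(0)+y\gamma'(0)+\tilde v\nu,\qquad V=e_y+\gamma'(0).$$
Then $\tilde X\circ\tau=\tilde X+2\pi V$. For $0\le y\le2\pi$ we have $v-\tilde v=\psi(y-2\pi)\,(Dv)\circ\tau^{-1}$. Hence $d\tilde X-dX=O(\epsilon e^{s/10})$ in $H^2$ there. For $s\le2\ell$ this is $O(\delta)$, and in that range
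\begin{equation}\label{per}
\nu\cdot\E(\tilde X)=\lambda(0)Z+O(\epsilon e^{s/10})\quad\text{in }H^1 .
\end{equation}

\emph{Step 2: the wings flatten out.} On a wing,
$$d\tilde X=e\,ds+V\,dy+\nu_\infty\,d\tilde v+O(e^{-s/2})\quad\text{in }H^2.$$
So in the flat coordinates $(s,y)$, equation (\ref{per}) has the form
$$\Delta\tilde v=\dv Q_V(\nabla\tilde v)+O(e^{-s/2}+\epsilon e^{s/10}).$$
Here $Q_V$ is holomorphic and independent of $(s,y)$, and its derivative is $O(\delta)$ in the relevant range. Let $\bar v(s)$ be the $y$-average of $\tilde v$, and let $E(s)$ be the $H^3$ norm of $\tilde v-\bar v$ on the window at $s$. Note that $E(s)\le C$ for $s\le2\ell$.

Project the equation onto functions of $y$-average zero. This allows us to subtract $Q_V(\nabla\bar v)$, which is independent of $y$. On such functions the Green's function decays like $e^{-|s|}$. Cutting off at both ends of $[0,2\ell]$, we obtain
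$$E(s)\le C(e^{-s}+e^{s-2\ell})+C\sum_{0\le t\le2\ell}e^{-|s-t|}\bigl(\delta E(t)+e^{-t/2}+\epsilon e^{t/10}\bigr).$$
Divide by $e^{-s/2}+\epsilon e^{s/10}+e^{s/2-\ell}$ and take the maximum over $s$. For small $\delta$ the term containing $E(t)$ is absorbed. It follows that $E(s)\le Ce^{-s/2}$ for $s\le\ell$. Consequently, for $s\le\ell$, both $V-\partial_y\tilde X$ and the difference between $d\tilde X$ and its $y$-average are pointwise $O(e^{-s/2})$.

\emph{Step 3: the flux in the direction $V$.} Let $\Pi^s$ denote the flux of $\Pi(d\tilde X)$ across a curve $s=\mathrm{const}$. Since $d\tilde X$ is periodic,
$$\int_{\{s\le\ell\}}V\cdot\E(\tilde X)=\sum_{\rm wings}\int_0^{2\pi}V\cdot\Pi^s\big|_{s=\ell}\,dy .$$
The definition of $\Pi$ gives $\Pi^s\cdot\partial_y\tilde X=0$. So on the right we may replace $V$ by $V-\partial_y\tilde X$. This has $y$-average zero, so we may also subtract from $\Pi^s$ its $y$-average. By step 2, the right side is $O(e^{-\ell})=O(\epsilon)$.

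By (\ref{normal}), $\E(\tilde X)=(\nu\cdot\E(\tilde X))\,\tilde\nu$, where $\tilde\nu=\nu+O(\delta)$ is determined by $\tilde\nu\cdot d\tilde X=0$ and $\tilde\nu\cdot\nu=1$. We have $V\cdot\tilde\nu=\nu_y+O(\delta)$. On the wings, also $V\cdot\tilde\nu=(V-\partial_y\tilde X)\cdot\tilde\nu=O(e^{-s/2})$. By (\ref{per}), the left side therefore equals
$$\lambda(0)\Bigl(\int\chi\nu_y^2+O(\delta)\Bigr)+O(\epsilon).$$
Hence $|\lambda(0)|\le C\epsilon$.
\end{proof}

\begin{prop}\label{exact}
For $m$ large and real $(g,c)$ in a ball of fixed radius, with $g$ even, there is a real displacement $\xi(g,c)$ with
$$\nu\cdot\E(\iota+\xi)=g,\qquad M(\xi)=c.$$
It vanishes at $(0,0)$ and is Lipschitz in $(g,c)$, uniformly in $m$.
\end{prop}

\begin{proof}
Consider the holomorphic map $(p,g,c)\mapsto m\lambda$, with values in the odd slow functions normed by $|\cdot|_0$. By lemma \ref{key} it is uniformly bounded on a fixed complex ball. By Cauchy's estimates, so are its first two derivatives on the ball of half the radius. It vanishes at the origin, and its derivative in $p$ there is $p_k\mapsto m\sigma(k/m)p_k$. By proposition \ref{long}, $|m\sigma(k/m)|\ge|k|/C$. So this derivative has a uniformly bounded inverse from $|\cdot|_0$ to $|\cdot|_1$. The implicit function theorem now solves $m\lambda=0$ for $p$, with uniform constants.
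\end{proof}

\subsection{Gluing Two Graphs}\label{sec:two}

A \emph{datum} consists of real functions $f_i$ on $P_i$ and vectors $\mu_i\in\R^2$, $i=1,2$, with $\|f_i\|_*+|\mu_i|\le\delta_0$. We topologize the data by the norm obtained from $\|\cdot\|_*$ on replacing $C^{3,1/2}$ with $C^3$.

For small $\delta_0$, the graphs of $w_i=w[f_i,\mu_i]$ meet transversally along a single curve $\Gamma$. Its projection to $P_i$ is a curve $r=\rho_i(y)$, where $|\rho_i|<\frac14$ and $\rho_i$ is bounded in $C^{5,1/2}$. Let $\Omega_i(d)$ be the strip $\{|r-\rho_i(y)|<d\}$.

\begin{prop}\label{two}
There is $\delta_0=\delta_0(\theta_0)>0$ with the following property. Fix $\theta\in[\theta_0,\pi/2]$, $d\in(0,\frac14)$ and $\varepsilon>0$. To each datum one can assign functions $\hat w_i$ on $P_i$ and a properly embedded $C^1$ surface $\hat\Sigma$, $2\pi$-periodic in $y$, such that
\begin{enumerate}
\item $\hat\Sigma$ is the disjoint union of the graphs of $\hat w_i$ over $P_i\setminus\Omega_i(d)$ and a connected set $K$, which lies within $3d$ of $\Gamma$ and adjoins all four half-graphs;
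\item $|\nabla\hat w_i|\le\delta_*$ and $\mu(\hat w_i)=\mu_i$;
\item $\hat f_i=\M\hat w_i-f_i$ is supported in $\Omega_i(d)$, satisfies $\|\hat f_i\|_{C^{3,1/2}}\le\varepsilon$, and depends continuously in $C^3$ on the datum;
\item if $f_i=0$ on $\Omega_i(2d)$ for $i=1,2$, then $\hat\Sigma$ is a smooth minimal surface near $\overline K$.
\end{enumerate}
\end{prop}

The essential point is that $\delta_0$ is independent of $d$ and $\varepsilon$.

\begin{proof}
Let $\xi$ be a real displacement of small norm and let $X=\iota+\xi$. Intrinsic and Euclidean distances on $S$ are comparable, so $X$ is a bi-Lipschitz embedding. It is $C^1$ because it is locally $H^3$. Let $\pi_i$ be the orthogonal projection onto $P_i$, and fix a large $s_1$. On the part $s\ge s_1$ of the wings $\pm e_i$, the differential of $\pi_iX$ is close to a fixed isometry. So these parts are graphs over half-planes of $P_i$, with gradient $O(\|\xi\|+e^{-s})$.

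\emph{Step 1: prescribing the mean curvature and the moments.} Let $\zeta(s)$ be a cut-off equal to $0$ for $s\le s_1$ and to $1$ for $s\ge s_1+1$. On the support of $\zeta$ in the wings $\pm e_i$, let $N$ be the normal of $X$ with $N\cdot n_i>0$ and $|N|=\sqrt{\det H}$. Put
$$\phi=m^{-1}\zeta\,f_i(\pi_iX/m),\qquad g(\xi)=(\nu\cdot N)\,\phi,$$
extended by zero. By (\ref{normal}), the equation $\nu\cdot\E(X)=g(\xi)$ says that $X/m$ has mean curvature $\zeta f_i$ on the wings and zero on the core.

We claim that $g(\xi)$ and its derivative in $\xi$ are $O(\delta_0)$ in $\G$. Where $lm\le s\le(l+1)m$, the point $\pi_iX/m$ has $l-1\le|r|\le l+2$. Let $b_l$ be the $C^3$ norm of $f_i$ on that region, so that $\sum b_l\le C\delta_0$. Both $d(\pi_iX)$ and $D(\pi_iX)$ are bounded. Hence $\phi=O(b_l/m)$ and $D\phi=O(b_l/m^2)$ in $C^1$. Since $|e^{2\pi ik/m}-1|\ge4|k|/m$, we get
$$\phi_k=O\bigl(b_l\,m^{-1}\langle k\rangle^{-1}\bigr)\quad\text{in }H^1,$$
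and so $\|\phi\|_\G\le C\delta_0$. For a variation $\eta$ of $\xi$ we have $|\pi_i\eta|\le Cm\|\eta\|$ and $|d\pi_i\eta|+|D\pi_i\eta|\le C\|\eta\|$, because $\pi_i\nu=O(e^{-s})$. The same argument then bounds the variation of $\phi$ by $C\delta_0\|\eta\|$. Finally, $\nu\cdot N$ is a polynomial in $d\xi$, and the claim follows from (\ref{alg}).

Let $\tilde M(\xi)\in\R^4$ be the moments of the graphs which represent the wings $+e_1,+e_2$ of $X/m$. It is given by the integral defining $M$, with the integrand replaced by $\varphi_b(e_i\cdot X/m)(n_i\cdot X)$ times the Jacobian of $\pi_iX$. For $s\le3m$ we have $|\xi|\le Cm\|\xi\|$. So $\tilde M-M$ is $O(1/m)$ at $\xi=0$, and its Lipschitz constant is $O(\|\xi\|+1/m)$.

It follows that for $\delta_0$ small and $m$ large, the map
$$(g,c)\longmapsto\bigl(g(\xi),\ (\mu_1,\mu_2)-\tilde M(\xi)+M(\xi)\bigr),\qquad\xi=\xi(g,c),$$
is a contraction of a ball of radius $C\delta_0$. Its fixed point depends continuously on the datum. It gives a surface $\Sigma_m=X(S)/m$ with $\|\xi\|\le C\delta_0$, with the mean curvature described above, and with moments $\mu_1,\mu_2$.

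\emph{Step 2: the limit $m\to\infty$.} We claim that, uniformly in the datum, the part $s\le s_1+1$ of $\Sigma_m$ converges to $\Gamma$, and the wings converge locally uniformly to the graphs of $w_1,w_2$.

Take any sequence of data, with $m\to\infty$. Along a subsequence, the $\mu_i$ converge and the $f_i$ converge in $C^3_{\rm loc}$. By lemma \ref{graphs}, the $w_i$ then converge locally to the solutions for the limiting datum. The curves $y\mapsto ye_y+\gamma(my)/m$ are within $C\delta_0$ of the $y$-axis in $H^2$. So we may assume that they converge in $C^1$ to a $C^{1,1/2}$ curve $\Gamma_\infty$.

The part $s\le s_1+1$ of $\Sigma_m$ converges to $\Gamma_\infty$ and has area $O(1/m)$ per period. The wings subconverge to four half-graphs with boundary $\Gamma_\infty$ and gradient at most $C\delta_0$. These solve $\M u=f_i$, and the convergence is locally $C^1$ in their interiors. A Lipschitz solution of such an equation is $C^1$ up to the boundary if the right side is bounded and the boundary and boundary values are $C^{1,1/2}$ \cite{GG}.

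Passing to the limit in the first variation formula for $\Sigma_m$, we find that the four unit conormals sum to zero along $\Gamma_\infty$. Four unit vectors in a plane with sum zero form two opposite pairs. Our conormals are within $C\delta_0$ of $\pm e_1,\pm e_2$, so the pairs consist of the two half-graphs over each $P_i$. These therefore form a $C^1$ weak solution of $\M u=f_i$ on $P_i$, with moments $\mu_i$. By lemma \ref{graphs} this solution is $w_i$, and hence $\Gamma_\infty=\Gamma$. This proves the claim.

\emph{Step 3: splicing.} For large $m$, the wings of $\Sigma_m$ over $P_i\setminus\Omega_i(d/4)$ form the graph of a function $\tilde w_i$ with $\M\tilde w_i=f_i$ and $|\nabla\tilde w_i|\le C\delta_0$. The difference $\tilde w_i-w_i$ solves a homogeneous linear elliptic equation in divergence form. By interior estimates, its coefficients are bounded in $C^{4,1/2}$ on $P_i\setminus\Omega_i(d/3)$, independently of $m$ and of the datum. So by step 2 and Schauder estimates, $\tilde w_i-w_i\to0$ in $C^{5,1/2}$ on $\Omega_i(d)\setminus\Omega_i(d/2)$, uniformly in the datum.

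Choose a smooth $\beta$ equal to $0$ on $[-\frac12,\frac12]$ and to $1$ outside $[-\frac34,\frac34]$. Put
$$\hat w_i=w_i+\beta\Bigl(\frac{r-\rho_i(y)}d\Bigr)(\tilde w_i-w_i),\qquad\hat\Sigma=\Sigma_m,$$
with one sufficiently large $m$ for all data. Then 1, 2 and the support and size conditions in 3 hold. The functions $\hat w_i$ depend continuously on the datum in $C^0_{\rm loc}$ and are bounded in $C^{5,1/2}_{\rm loc}$. This gives the continuity in 3. Under the hypothesis of 4, the mean curvature vanishes near $\overline K$, and a $C^1$ weak solution of the minimal surface equation is smooth.
\end{proof}

\subsection{Gluing All the Graphs}\label{sec:all}

We return to the planes $P_j$ of section \ref{sec:planes}. For positive numbers $\varepsilon_{jk}=\varepsilon_{kj}$, let $\mathcal K$ be the set of families $f=(f_{jk})_{j\ne k}$ in which $f_{jk}$ is a function on $P_j$ with
$$\operatorname{supp}f_{jk}\subset\{|r-r_{jk}|\le1\},\qquad\|f_{jk}\|_{C^{3,1/2}}\le\varepsilon_{jk}.$$
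With the product of the $C^3$ topologies, $\mathcal K$ is a compact convex subset of a Fr\'echet space. For $f\in\mathcal K$ put
$$f_j=\sum_kf_{jk},\qquad u_j=u[f_j],$$
as in part 3 of lemma \ref{graphs}, and let $G_j$ be the graph of $u_j$.

At the crossing of $P_j$ and $P_k$ we move the origin to $P_j\cap P_k$. Let $\mu_{jk}$ be the moments of $u_j$ in the shifted coordinate $r-r_{jk}$. We attach to the crossing the datum
\begin{equation}\label{datum}
(f_j-f_{jk},\ \mu_{jk}),\qquad(f_k-f_{kj},\ \mu_{kj}).
\end{equation}
Let $\Gamma_{jk}$ be the corresponding curve, and let $\Omega_{jk}(d)\subset P_j$ be the corresponding strips.

We choose the $\varepsilon_{jk}$ so small that the following conditions hold for all $f\in\mathcal K$.
\begin{enumerate}
\item[(a)] The sums $\sum_ke^{r_{jk}}\varepsilon_{jk}$ are finite, and each $u_j$ is defined, has an admissible graph, and satisfies $|\nabla u_j|\le\delta_*$.
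\item[(b)] For all $j\ne k$ we have $\sum_l\|f_{jl}\|_*+|\mu_{jk}|\le\min_{i\le j}\delta_0(\theta_i)$.
\item[(c)] $\Gamma_{jk}$ lies within $d_{jk}$ of $G_j\cap G_k$.
\end{enumerate}
Conditions (a) and (b) only require $\sum_ke^{r_{jk}}\varepsilon_{jk}$ to be small for each $j$, because $|\mu_{jk}|\le C\sup_{r\ge0}|u_j|$. For (c), note that $u_j=w[f_j,\mu_{jk}]$ by lemma \ref{graphs}. So near the crossing, $u_j$ differs from $w[f_j-f_{jk},\mu_{jk}]$ by $O(\varepsilon_{jk})$. Altogether each $\varepsilon_{jk}$ is subject to finitely many positive upper bounds, and the choice is possible.

For $j<k$, condition (b) lets us apply proposition \ref{two} to the datum (\ref{datum}), with $\theta_0=\theta_j$, $d=d_{jk}$ and $\varepsilon=\varepsilon_{jk}$. It gives a surface $\hat\Sigma_{jk}$ containing a set $K_{jk}$, functions $\hat w_{jk},\hat w_{kj}$, and new sources $\hat f_{jk},\hat f_{kj}$. By part 3 of the proposition, $\hat f\in\mathcal K$. The datum depends continuously on $f$, by (a) and dominated convergence. So $f\mapsto\hat f$ is a continuous self-map of $\mathcal K$. By the Schauder--Tychonoff theorem it has a fixed point, which we now call $f$.

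At the fixed point,
$$\M\hat w_{jk}=(f_j-f_{jk})+\hat f_{jk}=f_j=\M u_j.$$
The functions $\hat w_{jk}$ and $u_j$ have the same moments, and both have gradient at most $\delta_*$. By lemma \ref{graphs},
$$\hat w_{jk}=u_j\qquad\text{for all }k\ne j .$$
Thus all the towers on $P_j$ continue into the same sheet $G_j$. Moreover $f_{jk}$ is supported in $\Omega_{jk}(d_{jk})$. Let $G_j'$ be the part of $G_j$ over $P_j\setminus\bigcup_k\Omega_{jk}(d_{jk})$, and set
$$\Sigma=\bigcup_jG_j'\ \cup\ \bigcup_{j<k}K_{jk}.$$

Let $N_{jk}$ be the $8d_{jk}$-neighborhood of $G_j\cap G_k$. By lemma \ref{apart}, these neighborhoods are pairwise disjoint and locally finite, and $N_{jk}$ meets no third graph. By (c), $N_{jk}$ contains $\overline{K_{jk}}$ and the part of $G_j$ over $\Omega_{jk}(2d_{jk})$. So the doubled strips on each plane are pairwise disjoint, and $f_j-f_{jk}$ vanishes on $\Omega_{jk}(2d_{jk})$. By part 4 of proposition \ref{two}, $\hat\Sigma_{jk}$ is minimal near $\overline{K_{jk}}$. Also, $G_j$ is minimal near $G_j'$, because $f_j$ vanishes there.

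Inside $N_{jk}$, the set $\Sigma$ coincides with $\hat\Sigma_{jk}$. Near each of its other points it coincides with a single graph $G_j$. Hence $\Sigma$ is a smooth, embedded minimal surface without boundary, invariant under $y\mapsto y+2\pi$. It is closed in $\R^3$ by local finiteness, so it is properly embedded. It is connected because $K_{jk}$ is connected and adjoins both $G_j'$ and $G_k'$ on both sides of the removed strips.

Finally, $G_j'$ contains the graph over the square $0\le r,y\le1$, since all strips lie in $r\ge9$. These pieces are pairwise disjoint and have area at least $1$, and the $j$-th lies in $B_{h_j+3}$. If $l+4\le R<l+5$ for an integer $l\ge0$, we conclude that
$$\operatorname{Area}(\Sigma\cap B_R)\ge\#\{j:h_j<l+1\}\ge F(l+5)\ge F(R).$$
This proves the theorem. \qed

\end{document}
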